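\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm,geometry}
\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}\newcommand{\R}{\mathbb R}\newcommand{\C}{\mathbb C}
\newcommand{\G}{\mathcal G}\newcommand{\U}{\mathcal U}\renewcommand{\O}{\mathcal O}\newcommand{\Y}{\mathcal Y}
\newcommand{\SL}{\mathrm{SL}}\newcommand{\Nrd}{\mathrm{Nrd}}\newcommand{\inv}{^{-1}}\newcommand{\bs}{\backslash}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}

\title{Generic Generators of Unit Groups of Orders and Integral Group Rings\thanks{Mathematics Subject Classification: 16U60, 16S34, 22E40. Keywords and phrases: Group Rings, Unit Group, Division Algebra, Generators, Normal Subgroup Theorem.}}
\author{Claude}
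\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For most finite groups $G$, the Bass units and the bicyclic units generate a subgroup of finite index in $\U(\Z G)$. The main obstacle to such a description for all $G$ has been the lack of a construction of units in the division algebra components of $\Q G$. We give a construction that works in every component of real rank at least two. One takes a power of a single unit, obtained from a Bass or bicyclic unit, and conjugates it by short lattice vectors. These vectors need not be units and may be chosen freely. We prove that a finite list of such elements, of explicitly bounded length, generates a subgroup of finite index. The remaining components belong to a finite list covered by classical methods. The proof rests on a form of Margulis' Normal Subgroup Theorem that is effective, with polynomial bounds, uniformly over all orders in simple algebras. It also shows that in an infinite cover of the associated locally symmetric space the injectivity radius grows at least logarithmically.
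\end{abstract}

\section{Introduction}

The purpose of this paper is to construct finitely many generic generators of a subgroup of finite index in the unit group $\U(\Z G)$ of the integral group ring of a finite group $G$. This is Problem 23 in Sehgal's book \cite{Seh}.

Write $\Q G=\prod_i A_i$ with each $A_i$ simple, and let $\O_i$ be an order in $A_i$. By a theorem of Bass and Milnor \cite{Bass}, the Bass units account for the reduced norms. What is left is to generate, up to finite index, the groups $\SL_1(\O_i)$ of elements of reduced norm one. Ritter and Sehgal \cite{RS} and Jespers and Leal \cite{JLe} showed that the bicyclic units do so, with three exceptions: $A_i$ is a division algebra, the image of $G$ in $A_i$ is fixed point free, or $A_i$ is one of a few $2\times2$ matrix algebras. The last case is treated in \cite{EKV}. In the first two, the bicyclic units may all project trivially. Division algebras already occur for $Q_8\times C_7$ and $C_7\rtimes C_9$. We refer to \cite{JR} for a full account.

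Jespers, Kiefer and del R\'{\i}o \cite{JKR} proposed to attack these components through their actions on direct products of hyperbolic spaces, and they extended Poincar\'e's method to Hilbert modular groups. They name, as the goal behind that work, generic constructions of units generating large subgroups in orders of division algebras. There are algorithms which compute generators for a given order \cite{GS,BCNS}, and height bounds for generators of $S$-unit groups \cite{CS}. These locate units by searching for them. A generic construction requires an answer to the following two questions.
\begin{enumerate}
\item[(1)] Which formula produces many non-commuting units in a division algebra?
\item[(2)] How can one recognize, without a fundamental domain, that a finite set of units generates a subgroup of finite index?
\end{enumerate}

The answer to (1) cannot be a polynomial formula. Indeed, a non-constant polynomial with reduced norm one has a leading coefficient of reduced norm zero. We use instead the elements
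\begin{equation}\label{twist}
x\inv u^m x .
\end{equation}
Here $u$ is one fixed unit of an order $\O$, $x\in\O$ is not a zero divisor, and $m$ is the order of $u$ modulo the index $[\O:x\O]$. Such an element always is a unit of $\O$. We let $y$ run through a finite net in the ambient Lie group, and take any $x$ for which $xy$ is a short vector of the lattice $\O y$. Theorem~\ref{order} says that, in real rank at least two, the resulting units generate a subgroup of finite index in $\SL_1(\O)$, whatever choices are made. Lattice reduction also underlies the classical computation of units in number fields \cite{Buc}, but there a unit appears only when two reduced ideals coincide. Here every single reduction gives a unit. For group rings, $u$ comes from a Bass or bicyclic unit, and Theorem~\ref{groupring} gives generators for every finite group. The components of rank one, of which there are finitely many types, are taken from earlier work.

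The answer to (2) is Theorem~\ref{main}, and its proof takes up most of the paper. Let $\Gamma=\SL_1(\O)$ have rank at least two, and suppose that $\O$ has a $\Z$-basis of $n$ elements of norm at most $M$. Then a subgroup $\Lambda$ has finite index in $\Gamma$ as soon as
\[
\gamma\inv\Lambda\gamma \text{ contains a non-central element of norm at most } M \text{ whenever } \log\|\gamma\|\le M^{n^c},
\]
where $c$ is an absolute constant. If this is assumed for all $\gamma\in\Gamma$, the conclusion is known. It is due to Margulis \cite{Mar} for normal subgroups, to Fr\k{a}czyk and Gelander \cite{FG} for simple Lie groups, and to Bader, Gelander and Levit \cite{BGL} for products. These results give no bound on $\gamma$. Gekhtman, Machado, Solan and Yifrach \cite{GMSY} recently made \cite{FG} quantitative. For arbitrary discrete subgroups of simple groups they obtain a growth rate of the injectivity radius which is an iterated logarithm. For subgroups of $\Gamma$ we obtain a single logarithm (Corollary~\ref{cor}). We also cover products of hyperbolic spaces, where property (T) fails, and our bound is uniform in $\Gamma$.

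The division of the proof into an amenability half and a spectral gap half is that of Margulis. The first half is a quantitative form of the argument with a singular flow in \cite{Mar} and \cite{NZ}, with a Littlewood--Paley estimate in place of the Lebesgue density theorem. The second half is inspired by \cite{Sha} and \cite{BGL}.

Our result has two limitations. The list of generators is far too long for computation: for $\Z G$ its length is triply exponential in a power of $|G|$, with an effective exponent that we have not calculated. Moreover, we do not determine relations.

The paper is arranged as follows. Section 2 fixes the notation. In Section 3 we construct an almost invariant function. Section 4 supplies a substitute for property (T) on products of hyperbolic spaces. Section 5 contains the criterion for finite index and Section 6 the generators. The known results that we use are stated in an appendix.

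\section{Background}

Let $A$ be a simple $\Q$-algebra of dimension $n$ with centre $K$. Fix an isomorphism
\[
A\otimes\R=\prod_v M_{r_v}(D_v),
\]
where $v$ runs through the infinite places of $K$ and $D_v$ is $\R$, $\C$ or the Hamilton quaternions $\mathbf H$. The \emph{norm} $\|x\|$ is the maximum of the operator norms of the components $x_v$. The \emph{rank} of $A$ is $\sum_v(r_v-1)$. Put $\G_v=\SL_{r_v}(D_v)$ and $\G=\prod_{r_v\ge2}\G_v$. We view $\G$ inside $A\otimes\R$, with the remaining components equal to $1$.

Let $\O$ be an order in $A$, and let $M\ge2$ be an integer such that $\O$ has a $\Z$-basis of elements of norm at most $M$. Unless stated otherwise, the rank is at least two. Then $\Gamma=\SL_1(\O)$ projects injectively onto a lattice in $\G$. By strong approximation, $\Gamma\G_v$ is dense in $\G$ for every factor $\G_v$ of $\G$. We speak of the \emph{hyperbolic case} if all $r_v\le2$. In that case $\G$ has at least two factors, and $\Gamma$ acts on a direct product of hyperbolic spaces of dimensions $2$, $3$ and $5$.

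The Euclidean norm on the Lie algebra defines a left invariant metric and a Haar measure on $\G$. We write $\pi$ for right translation of functions. We write $\nabla f$ for the vector of derivatives of $f$ along an orthonormal basis of left invariant vector fields.

\begin{notation}
A positive number is \emph{moderate} if it is at most $M^{n^c}$, for an effectively computable absolute constant $c$. We write $X\preceq Y$ if $X$ is at most a moderate multiple of $Y$. The phrase ``for every moderate $Q$ there is a moderate $T$'' means that one can take $T\le(MQ)^{n^c}$ for each $Q\ge1$.
\end{notation}

A product of $n^{O(1)}$ moderate numbers is moderate. Our proofs make an absolutely bounded number of successive choices of moderate parameters.

\begin{definition}
A subgroup $\Lambda$ of $\Gamma$ is \emph{$R$-confined} if, for every $\gamma\in\Gamma$ with $\log\|\gamma\|\le R$, the group $\gamma\inv\Lambda\gamma$ contains a non-central element of norm at most $M$.
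\end{definition}

\begin{lemma}\label{arith}
\begin{enumerate}
\item If $b\in\O$ is not central and $\|b\|\le M$, then each $b_v$ is at distance $\succeq1$ from the centre of $M_{r_v}(D_v)$.
\item Some ball $B\subseteq\G$ around $1$, of radius $\succeq1$, embeds in $\Gamma\bs\G$.
\item For every $Q\ge1$, at most $(MQ)^{n^{O(1)}}$ elements of $\O$ have norm at most $Q$. Consequently, for $\Lambda\le\Gamma$ and $f\in L^2(\Lambda\bs\G)$,
\begin{equation}\label{overlap}
\sum_{\gamma\in\Lambda\bs\Gamma}\int_{\|y\|\le Q}|f(\gamma y)|^2\,dy\le(MQ)^{n^{O(1)}}\|f\|_2^2 .
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
Let $0\ne z\in\O$. For some basis element $o$, the reduced trace of $zo$ is a non-zero algebraic integer. Its absolute value at $v$ is at most $nM\|z_v\|$. Hence $\|z\|\ge1/(nM)$, and if $\|z\|$ is moderate then $\|z_v\|\succeq1$ for every $v$. For 1, apply this to $z=bo'-o'b$ with $o'$ a suitable basis element. For 2, apply it to $z=\gamma-1$. The count in 3 follows by packing. It bounds the fibres of the map $\{\|y\|\le Q\}\to\Gamma\bs\G$, which gives \eqref{overlap}.
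\end{proof}

\begin{lemma}\label{dense}
Let $\G_1$ be a product of some, but not all, of the factors of $\G$. If $g\in\G_1$ has moderate norm and $\eta\succeq1$, then there is $\gamma\in\Gamma$ of moderate norm whose component in $\G_1$ is within $\eta$ of $g$.
\end{lemma}

\begin{proof}
Let $B'$ be a sufficiently small ball around $1$, of radius $\succeq1$. Let $a$ be a real diagonal element of an omitted factor, with sufficiently large moderate norm. Lemmas~\ref{volume} and~\ref{gap}, applied to bump functions on $B'$ and $gB'$, show that $gB'a$ meets $\Gamma B'$. Take $\gamma\in\Gamma\cap gB'aB'^{-1}$.
\end{proof}

We will also use Gaussian elimination with pivoting. It shows that every element of moderate norm in $\SL_r(D_v)$, $2\le r\le n$, is a product of $n^{O(1)}$ elementary matrices with moderate entries, in a sequence of positions fixed in advance. (For $\mathbf H$, use that every quaternion of norm one is a commutator.) We denote this product by $\theta(t)$, where $t$ is the vector of real coordinates of the entries. Both $\theta(t)$ and $\theta(t)\inv$ are polynomial in $t$, of degree $n^{O(1)}$. For a product of factors we use the product of these maps.

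\section{An almost invariant function}

Fix a factor $\G_v=\SL_r(D)$ of $\G$. Write its elements in blocks of sizes $r-1$ and $1$, and denote the blocks of $\beta_v$, for $\beta\in\G$, by $\beta_{ij}$. For a column $\xi\in D^{r-1}$ put
\[
\nu(\xi)=\begin{pmatrix}1&\xi\\0&1\end{pmatrix},\qquad a=2^{-1/r}\begin{pmatrix}1&0\\0&2\end{pmatrix},
\]
so that $a\nu(\xi)a\inv=\nu(\xi/2)$. Let $L$ be the centralizer of $a$ in $\G$. It contains all the other factors. If $\beta_{21}\xi+\beta_{22}\ne0$ then
\begin{equation}\label{bruhat}
\beta\,\nu(\xi)=\nu(\beta\cdot\xi)\,\kappa(\beta,\xi)\,\bar\nu,\qquad \beta\cdot\xi=(\beta_{11}\xi+\beta_{12})(\beta_{21}\xi+\beta_{22})\inv .
\end{equation}
Here $\bar\nu\in\G_v$ is block lower unipotent, and $\kappa(\beta,\xi)\in L$ agrees with $\beta$ outside $v$ and has component
\[
\mathrm{diag}\bigl(\beta_{11}-(\beta\cdot\xi)\beta_{21},\ \beta_{21}\xi+\beta_{22}\bigr)
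\]
at $v$. A direct calculation shows that
\begin{equation}\label{transv}
\kappa(\beta,0)\inv\kappa(\beta,\xi)=\mathrm{diag}(1-\xi\beta_{22}\inv\beta_{21},\,1)\in\G_v\qquad\text{if }\beta_{21}\xi=0\ne\beta_{22}.
\end{equation}

The next lemma turns elements of $\Lambda$ into approximate symmetries of a function on $L$. Let $I$ be the unit cube of the real vector space $D^{r-1}$.

\begin{lemma}\label{zoom}
For every moderate $Q$ there is a moderate integer $T$ with the following property. Let $\Lambda\le\Gamma$. Let $\varphi:\G\to[-1,1]$ be left $\Lambda$-invariant, $e^Q$-Lipschitz, and $1$-Lipschitz along the cosets $xL$. Let $y$ be a random element of $\G$ whose image in $\Gamma\bs\G$ has density at most $Q$, and let $\zeta\in I$ be uniform and independent of $y$. Then there is $0\le J\le T$ such that, with probability at least $1-1/Q$, the function
\[
F(h)=\int_I\varphi\bigl(y\,\nu(\zeta+2^{-J}\xi)\,a^Th\bigr)\,d\xi\qquad(h\in L)
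\]
behaves as follows. For every $g\in\G$ with $\|g\|\le Q$ there is $0\le j\le T$ such that $x=y\nu(\zeta)a^j$ satisfies:
\begin{enumerate}
\item $x=\gamma g'$ with $\gamma\in\Gamma$ and $\|g'-g\|\le1/Q$;
\item $|F(\kappa(\beta,\xi)h)-F(h)|\le1/Q$ whenever $\beta\in x\inv\Lambda x$, $h\in L$, and $\|\beta\|$, $\|h\|$, $|\xi|$, $|\beta_{21}\xi+\beta_{22}|\inv$ are at most $Q$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $x_j=y\nu(\zeta)a^j$. Cover $\{\|g\|\le Q\}$ by a moderate number of sets of diameter at most $1/Q$, each carrying a smooth bump function with moderate derivatives and integral one. Regard these as functions $\chi$ on $\Gamma\bs\G$. By Lemma~\ref{gap}, the average of $\pi(a^j)\chi$ over $W$ consecutive values of $j$ has variance $\preceq1/W$. By Chebyshev's inequality we can fix a moderate $W$ such that, for any given window $J\le j<J+W$, with probability at least $1-1/(2Q)$ the points $\Gamma x_j$ visit the supports of all the $\chi$. This gives 1. It remains to find a window on which 2 holds for every $j$.

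For a function $\psi$ on $D^{r-1}$ and $h\in L$ put
\[
I_j(\psi,h)=\int\varphi\bigl(x_j\nu(\xi)a^{T-j}h\bigr)\psi(\xi)\,d\xi=\int\Phi_h(\zeta+2^{-j}\xi)\psi(\xi)\,d\xi,
\]
where $\Phi_h(\zeta)=\varphi(y\nu(\zeta)a^Th)$. Thus $F(h)=I_J(1_I,h)$.

Suppose that $\psi$ is the difference of the uniform densities on two cubes of side $\succeq1$ contained in a moderate ball. Then $|\hat\psi(\tau)|\preceq\min(|\tau|,|\tau|\inv)$, so $\sum_j|\hat\psi(2^{-j}\tau)|^2\preceq1$. Only the values of $\Phi_h$ on a moderate ball are involved. Hence Plancherel's theorem gives
\begin{equation}\label{LP}
\sum_{j\ge0}\mathbb E\,|I_j(\psi,h)|^2\preceq1,
\end{equation}
with a bound independent of $T$.

Let $Q_1$ be a moderate number, to be chosen below, and fix a sufficiently fine grid of mesh $\succeq1$. Every $Q_1$-Lipschitz probability density supported in $\{|\xi|\le Q_1\}$ is within $1/(20Q)$, in $L^1$, of a convex combination of the uniform densities on the cubes of the grid. Also, $I_j$ is $1$-Lipschitz in $h$, so it suffices to consider $h$ in a net of moderate size in $\{\|h\|\le Q_1\}$. Sum \eqref{LP} over this net and over the differences between $1_I$ and the uniform densities on $I/2$ and on the relevant grid cubes. The cube $I/2$ controls $I_{j+1}(1_I,h)-I_j(1_I,h)$. Some window of length $W$ in $[0,T/2]$ contributes $\preceq W/T$ to the total. By Markov's inequality, if $T$ is a large enough moderate number, then with probability at least $1-1/(2Q)$
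\begin{equation}\label{flat}
|I_j(\psi,h)-F(h)|\le1/(4Q)
\end{equation}
for all $j$ in the window, all $\|h\|\le Q_1$, and all probability densities $\psi$ as above.

Now let $\beta$, $\xi$, $h$ be as in 2, with $x=x_j$. Let $\psi$ be a bump density on the ball of radius $\eta$ around $\xi$. As $\varphi$ is $\Lambda$-invariant, we may replace $x_j$ by $x_j\beta$ in $I_j(\psi,h)$ and apply \eqref{bruhat}. Moving $\bar\nu$ to the right of $a^{T-j}h$ brings it within distance $\preceq2^{-T/2}$ of $1$. On the support of $\psi$, the function $\kappa(\beta,\cdot)$ varies by $\preceq\eta$. Therefore
\[
\bigl|I_j(\psi,h)-I_j(\beta_*\psi,\kappa(\beta,\xi)h)\bigr|\preceq\eta+e^Q2^{-T/2},
\]
where the implied factor depends only on $M$, $n$ and $Q$. Choose $\eta\succeq1$ so that the first term contributes at most $1/(4Q)$. Next choose $Q_1$ so that \eqref{flat} applies to $\psi$, $\beta_*\psi$, $h$ and $\kappa(\beta,\xi)h$. Finally choose $T$ large enough for \eqref{flat}, and so that the second term contributes at most $1/(4Q)$. Then 2 follows.
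\end{proof}

The following two lemmas show that a confined subgroup provides enough symmetries.

\begin{lemma}\label{higher}
Assume $r\ge3$ and let $H=\SL_{r-1}(D)$ be the upper left block of $\G_v$. For each $t$ in the unit cube, let $b_t\in\Gamma$ be non-central of norm at most $M$. Then every $h\in H$ of moderate norm is a product of $n^{O(1)}$ elements \eqref{transv}, in each of which $\beta=\theta(t)\inv b_t\theta(t)$ for some $t$, and $|\xi|$ and $|\beta_{22}|\inv$ are moderate.
\end{lemma}

\begin{proof}
By Lemma~\ref{arith} there is $b$ such that the closure of $\{t:b_t=b\}$ has measure $\succeq1$. Put $\beta(t)=\theta(t)\inv b\theta(t)$ and let $\xi$ be a unit vector.

As $b_v$ is at distance $\succeq1$ from the centre, it has a conjugate, by an elementary matrix of norm at most $2$, with an off-diagonal entry of size $\succeq1$. Conjugating further by a signed permutation and by a unitary element of $H$, we find a moderate $t$ with $|\beta(t)_{21}\xi|\succeq1$. Conjugation by $\nu(\xi)$ adds $\beta_{21}\xi$ to $\beta_{22}$, so also $|\beta(t)_{22}|\succeq1$ for some moderate $t$. By Lemma~\ref{remez}, both inequalities hold simultaneously for some $t$ with $b_t=b$.

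We now choose $r-1$ rows $\beta_{22}\inv\beta_{21}$ in turn, each time taking $\xi$ in the common kernel of the previous ones. They form a matrix $\Xi$ such that $\|\Xi\|$ and $\|\Xi\inv\|$ are moderate. For every elementary matrix $E$, the matrix $\Xi\inv E\,\Xi$ is of the form \eqref{transv}. Apply Gaussian elimination to $\Xi h\Xi\inv$.
\end{proof}

\begin{lemma}\label{loops}
In the hyperbolic case, let $\G=\G_1\times\G_2$ be a partition of the factors into two non-empty sets. There is a moderate $Q_0$ with the following property. If $1\preceq\rho\le1/Q_0$, then there is a moderate $R$ such that every $R$-confined subgroup contains elements of moderate norm with $\G_1$-components $\exp(\rho Z_i)$. Here the $Z_i$ form a basis of the Lie algebra of $\G_1$, and this basis and its dual have norms at most $Q_0$.
\end{lemma}

\begin{proof}
All the constants implied by $\preceq$ in this proof are independent of $\rho$. Let $\theta$ parametrize $\G_1$. For $t$ in the unit cube, Lemma~\ref{dense} gives $\gamma_t\in\Gamma$, of norm at most $(M/\rho)^{n^{O(1)}}$, whose $\G_1$-component is within $\rho^2$ of $\theta(t)$. The subgroup contains $\gamma_tb_t\gamma_t\inv$ for some non-central $b_t$ with $\|b_t\|\le M$. We make these choices piecewise constant in $t$.

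Divide the cube into equal subcubes with side between $\rho/2$ and $\rho$. Pick a subcube at random, and pick $t,t'$ in it independently. There is only a moderate number of possible values of $b_t$. So, by the Cauchy--Schwarz inequality, there is $b$ such that $b_t=b_{t'}=b$ with probability $\succeq1$. The corresponding pairs $(t,s)$, with $s=(t'-t)/\rho$, form a set $\mathcal E$ of measure $\succeq1$.

Put $\beta(t)=\theta(t)b\theta(t)\inv$ and $Z(t,s)=\beta(t)\inv\partial_s\beta(t)$, which is polynomial in $(t,s)$. For $(t,s)\in\mathcal E$ the subgroup contains $(\gamma_tb\gamma_t\inv)\inv\gamma_{t'}b\gamma_{t'}\inv$. Its $\G_1$-component is $\exp(\rho Z)$ with $|Z-Z(t,s)|\preceq\rho$.

Let $\ell$ be a linear form of norm one on the Lie algebra of $\G_1$. We claim that $\sup|\ell(Z(t,s))|\succeq1$ on the unit cube. By setting coordinates of $s$ equal to zero, we may assume that $\G_1$ is one of the three simple groups $\SL_2(D)$. As $\theta$ is onto and $b$ is not central, the values of $Z$ span a non-zero ideal. So the supremum is positive. It is a continuous semi-algebraic function of $(\ell,b)$, and the claim follows from the \L ojasiewicz inequality and Lemma~\ref{arith}.

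By Lemma~\ref{remez}, $|\ell(Z(t,s))|\succeq1$ somewhere on $\mathcal E$. If $Q_0$ is large, the same holds for the corresponding $Z$. Choose the $Z_i$ in turn, each time with $\ell$ vanishing on the previous ones.
\end{proof}

In the hyperbolic case put $\G_0=\G$. Otherwise let $\G_0$ be a factor $\G_v$ with $r_v\ge3$. We can now state the main result of this section.

\begin{proposition}\label{folner}
For every moderate $Q_*$ there are moderate $R_0$ and $R$ with the following property. If $\Lambda$ is $R$-confined, then there is a unit vector $f\in L^2(\Lambda\bs\G)$, supported in the image of $\{\log\|g\|\le R_0\}$, such that
\[
\|\pi(h)f-f\|_2\le1/Q_*\qquad\text{for all }h\in\G_0\text{ with }\|h\|\le Q_*.
\]
\end{proposition}

\begin{proof}
We first define a measure. Let $P$ be the upper triangular subgroup of $\G$ and let $R_1$ be moderate. Let $\mu$ be the law of $y=g_0\,w\,k\exp X$, with independent factors chosen as follows:
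\begin{itemize}
\item $g_0$ is uniform in $B$;
\item $w$ is uniform among the unipotent elements of $P$ with real coordinates in $[-1,1]$;
\item $k$ is uniform in the group of unitary diagonal elements;
\item $X$ is uniform in the ball of radius $R_1$, in the real diagonal subalgebra, around the point where all simple roots take the value $-3R_1$.
\end{itemize}
The image of $\mu$ in $\Gamma\bs\G$ has a density with a moderate bound independent of $R_1$. Conjugation by $\exp X$ contracts the unipotent radical of $P$ by a factor at least $e^{R_1}$. Hence, if $R_1$ is large compared with $\log\|p\|$, then in total variation
\begin{equation}\label{Pinv}
\|\mu p-\mu\|\preceq(1+\log\|p\|)/R_1\qquad(p\in P).
\end{equation}

Call $\varphi$ a \emph{test function} if it is left $\Lambda$-invariant and $|\varphi|,|\nabla\varphi|,|\nabla^2\varphi|\le1$. We claim that, for every moderate $Q'$, one can choose $R_1$ and $R$ so that
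\begin{equation}\label{weak}
\Bigl|\int\varphi(yh)\,d\mu(y)-\int\varphi(y)\,d\mu(y)\Bigr|\le1/Q'
\end{equation}
for all test functions and all $h\in\G_0$ with $\|h\|\le Q'$.

We use Lemma~\ref{zoom}, choosing first $Q$, then $T$, then $R_1$ and finally $R$. By \eqref{Pinv}, $\mathbb E F(h)$ is within $1/Q$ of $\int\varphi(yh)\,d\mu$. So it is enough to bound $|F(h)-F(1)|$ on the event described in that lemma. The elements $\gamma$ which occur there have moderate $\log\|\gamma\|$, so the hypothesis on $\Lambda$ applies to them.

Suppose first that $\G_0=\G_v$ with $r\ge3$. For each $t$ in the unit cube take $g=\theta(t)$, and choose a non-central $b_t\in\gamma\inv\Lambda\gamma$ of norm at most $M$. Then $g'^{-1}b_tg'$ belongs to $x\inv\Lambda x$ and is at distance $\preceq1/Q$ from $\theta(t)\inv b_t\theta(t)$. Apply part 2 of Lemma~\ref{zoom} at $0$ and at $\xi$, and use that $F$ is Lipschitz. It follows that left multiplication by any of the factors in Lemma~\ref{higher} changes $F$ by $\preceq1/Q$ at each of the partial products. The implied factors do not depend on $Q$. For large $Q$ this proves \eqref{weak} for $h\in H$.

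The same argument, with blocks of sizes $1$ and $r-1$, applies to the lower right block $H'$ and the same measure $\mu$. Every element of $\G_v$ of moderate norm is a product of $n^{O(1)}$ elements of $H\cup H'$ of moderate norm. Moreover, a right translate of a test function by an element of moderate norm is a moderate multiple of a test function. So \eqref{weak} follows.

In the hyperbolic case fix $v$, and let $\G_1$ be the product of the other factors. The group $L_v=L\cap\G_v$ is the product of $\R$ and a compact group. Replace $\varphi$ by the average of $\varphi(\cdot\,z)$ over $\{z\in L_v:\log\|z\|\le Q/2\}$. By \eqref{Pinv}, this changes the integrals in \eqref{weak}, for $h\in\G_1$, by at most $1/Q$. The new function satisfies the hypotheses of Lemma~\ref{zoom}, and
\[
|F(hz)-F(h)|\preceq(1+\log\|z\|)/Q\qquad(z\in L_v).
\]
Take $g=1$, and apply Lemma~\ref{loops} to $\gamma\inv\Lambda\gamma$, with $\rho$ chosen before $Q$. Let $\beta$ be the conjugate by $g'$ of one of the resulting elements. Then $|\beta_{21}\xi+\beta_{22}|\succeq1$ for $\xi=0$ or $\xi=1$. Hence, for large $Q$,
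\[
\bigl|F(g'^{-1}\exp(\rho Z_i)g'h)-F(h)\bigr|\le\rho^2\qquad(h\in\G_1,\ \|h\|\le Q').
\]
The second derivatives of $F$ along $\G_1$ are at most $1$. Taylor's formula therefore shows that its first derivatives along $\G_1$ are $\preceq\rho$ on this set, with an implied factor independent of $\rho$. For small $\rho$ we get \eqref{weak} on $\G_1$. Two choices of $v$ give it on $\G$. This proves the claim.

Finally, let $\chi$ be a smooth probability density on $B$ with moderate derivatives, and let $\sigma$ be the density of the image of $\mu*\chi$ in $\Lambda\bs\G$. For $h\in\G_0$ put $\chi_h=\pi(h)\chi-\chi$. Then
\[
\|\pi(h)\sigma-\sigma\|_1=\sup_{\varphi_0}\iint\varphi_0(yg)\chi_h(g)\,dg\,d\mu(y),
\]
where $\varphi_0$ runs through the $\Lambda$-invariant functions with $|\varphi_0|\le1$. Convolving $\chi_h$ with a bump density of radius $\varepsilon\succeq1$ changes the integral by $\preceq\varepsilon$. It amounts to replacing $\varphi_0$ by a moderate multiple of a test function. By \eqref{weak}, the integral over $y$ then depends, up to a small error, only on the coset $g\G_0$. But $\chi_h$ has integral zero on every such coset. So $\|\pi(h)\sigma-\sigma\|_1\le Q_*^{-2}$ for suitable $\varepsilon$ and $Q'$, and $f=\sqrt\sigma$ is as required.
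\end{proof}

\section{Direct products of hyperbolic spaces}

Throughout this section we are in the hyperbolic case, and $\G=\G_1\times\G_2$ is as in Lemma~\ref{loops}. We write $\nabla_i$ for the derivatives along $\G_i$. A function on $\Lambda\bs\G$ has \emph{radius} $R'$ if it is supported in the image of $\{\log\|g\|\le R'\}$.

\begin{lemma}\label{poincare}
For every $\varepsilon\succeq1$ there is a moderate $Q$ such that, if $\Lambda$ is $(R'+Q)$-confined and $f$ is smooth of radius $R'$, then
\[
\|\nabla_1f\|_2\le\varepsilon\|\nabla_1^2f\|_2+Q\bigl(\|\nabla_2f\|_2+\|\nabla_2\nabla_1f\|_2\bigr).
\]
\end{lemma}

\begin{proof}
Consider a coset $\Lambda\gamma$ such that $\Lambda\gamma B$ meets the support of $f$. It has a representative with $\log\|\gamma\|\le R'+1$, so Lemma~\ref{loops} applies to $\gamma\inv\Lambda\gamma$. If $(\exp(\rho Z_i),\lambda_i)$ is one of the resulting elements, then
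\[
f(\gamma\exp(\rho Z_i)y)-f(\gamma y)=f(\gamma\lambda_i\inv y)-f(\gamma y).
\]
Expand the left side by Taylor's formula. Write the right side as an integral along a path of moderate norm and length from $1$ to $\lambda_i\inv$ in $\G_2$. Square, integrate over $y\in B$ and sum over the cosets. If $w(y)^2=\sum_{\gamma\in\Lambda\bs\Gamma}|\nabla_1f(\gamma y)|^2$, then \eqref{overlap} yields
\[
\|w\|_{L^2(B)}\le\rho\,Q_1\|\nabla_1^2f\|_2+Q_2\|\nabla_2f\|_2,
\]
where $Q_1$ and $Q_2$ are moderate and $Q_1$ is independent of $\rho$.

Now $w$ is a Lipschitz function on $\Gamma\bs\G$, with $\|w\|_2=\|\nabla_1f\|_2$ and $\|\nabla_2w\|_2\le\|\nabla_2\nabla_1f\|_2$. By Lemmas~\ref{volume} and~\ref{gap}, $\|w\|_2\preceq\|w\|_{L^2(B)}+\|\nabla_2w\|_2$. It remains to take $\rho$ small.
\end{proof}

On each of the three groups $\SL_2(D)$ fix a smooth, symmetric, compactly supported probability density which is positive at $1$, and take its convolution square. Let $\chi_i$ be the product of these over the factors of $\G_i$. The operators $S_i=\pi(\chi_i)$ on $L^2(\Lambda\bs\G)$ commute, and $0\le S_i\le1$. Put $S=S_1S_2$ and
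\[
E(f)=\langle(1-S)f,f\rangle=\frac12\int\|\pi(g)f-f\|_2^2\,\chi_1(g_1)\chi_2(g_2)\,dg .
\]

\begin{lemma}\label{decay}
We have $\|\nabla Sf\|_2^2\preceq E(f)$. Moreover, there is a moderate $Q$ such that, if $\Lambda$ is $(R'+Q)$-confined and $f\in L^2(\Lambda\bs\G)$ has radius $R'$, then $E(Sf)\le(1-1/Q)E(f)$.
\end{lemma}

\begin{proof}
By the triangle inequality, $\|\pi(g)f-f\|_2^2\preceq\langle(1-S_i)f,f\rangle$ for every $g$ in the support of $\chi_i$. A derivative $\psi$ of $\chi_i$ of order $1$, $2$ or $3$ has integral zero, and so $\pi(\psi)^*\pi(\psi)\preceq1-S_i$. Operators coming from $\G_1$ commute with those coming from $\G_2$, and $1-S_i\le1-S$. Hence, for $1\le k,l\le3$,
\[
\|\nabla_i^kSf\|_2^2\preceq E(f),\qquad\|\nabla_1^k\nabla_2^lSf\|_2^2\preceq\|(1-S)f\|_2^2\le E(f)-E(Sf).
\]
Since the Lie algebra of $\G_i$ is spanned by brackets,
\[
E(Sf)\preceq\|\nabla Sf\|_2^2\preceq\|\nabla_1^2Sf\|_2^2+\|\nabla_2^2Sf\|_2^2 .
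\]
Apply Lemma~\ref{poincare} to the components of $\nabla_1Sf$ and, with the indices interchanged, to those of $\nabla_2Sf$. For a suitable $\varepsilon$ and a moderate $Q'$ we obtain
\[
E(Sf)\le\tfrac12E(f)+Q'\bigl(E(f)-E(Sf)\bigr).
\]
The result follows by rearranging.
\end{proof}

\begin{lemma}\label{small}
For some moderate $R_0$, the elements $\gamma\in\Gamma$ with $\log\|\gamma\|\le R_0$ generate a subgroup of finite index.
\end{lemma}

\begin{proof}
If $\Gamma\bs\G$ has moderate diameter, then such elements generate $\Gamma$. Otherwise, consider disjoint balls of radius $4^{-n}$ along a minimizing geodesic starting at the identity coset. By Lemma~\ref{volume}, one of them, at moderate distance, is not embedded. This gives $1\ne1+z\in\Gamma$, with $\log\|1+z\|$ moderate, which has a $\G$-conjugate within $2^{-n}$ of $1$.

The determinant of $z$ acting on $\O$ is an integer of absolute value less than $1$. So $A$ is not a division algebra. Thus $A$ is a $2\times2$ matrix algebra over a division algebra, and all $r_v=2$. All eigenvalues of $z$ on $\O$ then have absolute value less than $1$, so $z$ is nilpotent and $z^2=0$.

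Some basis element $o$ of $\O$ moves the line which is the image of $z$. Put $x=o+2M$, which is invertible in $A$, and $z'=[\O:x\O]\,xzx\inv\in\O$. Then $1+z\O z$ and $1+z'\O z'$ are lattices in the unipotent radicals of two opposite parabolic subgroups. They are generated by elements whose norm has moderate logarithm. Now apply Lemma~\ref{unip}.
\end{proof}

\section{A criterion for finite index}

\begin{theorem}\label{main}
There is an effectively computable absolute constant $c$ with the following property. Let $A$ be a simple $\Q$-algebra of dimension $n$ and rank at least two. Let $\O$ be an order in $A$ with a $\Z$-basis of norm at most $M$, where $M\ge2$, and let $\Lambda\le\Gamma=\SL_1(\O)$. Suppose that $\gamma\inv\Lambda\gamma$ contains a non-central element of norm at most $M$ for every $\gamma\in\Gamma$ with $\log\|\gamma\|\le M^{n^c}$. Then $\Lambda$ has finite index in $\Gamma$.
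\end{theorem}

\begin{proof}
Suppose first that $\G_0=\G_v$ with $r_v\ge3$. This group contains $\SL_3(\R)$, which has property (T). By Proposition~\ref{folner}, there is a non-zero $\SL_3(\R)$-invariant $f\in L^2(\Lambda\bs\G)$. By Moore's theorem it is $\G_v$-invariant, and after smoothing we may assume that it is continuous. Choose $g$ with $\sum_{\Lambda\bs\Gamma}|f(\gamma g)|^2<\infty$. The values of $f$ on the dense set $\Gamma g\G_v$ can accumulate only at $0$. So $f(\G)$ is countable. As $\G$ is connected, $f$ is a non-zero constant. Hence $\Lambda\bs\G$ has finite volume.

Now consider the hyperbolic case, and let $Q$ be as in Lemma~\ref{decay}. Proposition~\ref{folner} gives a unit vector $f_0$ of moderate radius $R_0$ with $E(f_0)\le(4Q)^{-2}$. We may assume that $R_0$ is also as in Lemma~\ref{small}. Let $\Sigma$ consist of the elements in that lemma and their inverses, and put $\mathcal B=\{y\in\G:\log\|y\|\le R_0\}$.

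The function $f_j=S^jf_0$ has radius $R_0+O(j)$. We will only use moderate values of $j$. So, if $c$ is large enough, Lemma~\ref{decay} gives
\[
E(f_j)\le(4Q)^{-2}\varepsilon_j,\qquad\text{where }\varepsilon_j=(1-1/Q)^j .
\]
As $\|f_{j+1}-f_j\|_2^2\le E(f_j)$, it follows that $\|f_{j+1}-f_0\|_2\le1/2$.

For $y\in\G$ define $\psi_y\in\ell^2(\Lambda\bs\Gamma)$ by $\psi_y(\Lambda\gamma)=f_{j+1}(\gamma y)$. There is a moderate $R_1$, independent of $j$, such that
\[
\int_{\mathcal B}|\psi_y(\Lambda)|^2dy\ge\frac14,\qquad
\int_{\mathcal B}\|\psi_y\|^2dy\le e^{R_1},\qquad
\int_{\mathcal B}\sum_{s\in\Sigma}\|\psi_{sy}-\psi_y\|^2dy\le e^{R_1}\varepsilon_j .
\]
The first inequality holds because $f_0$ is supported in $\Lambda\mathcal B$, and the second is \eqref{overlap}. For the third, integrate $\nabla f_{j+1}$ along a path from $1$ to $s$, and use \eqref{overlap} and the first part of Lemma~\ref{decay}.

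Let $N=\lceil9e^{R_1}\rceil$. By these inequalities, a scalar multiple $\psi$ of some $\psi_y$ satisfies
\[
\psi(\Lambda)=1,\qquad\|\psi\|^2<N,\qquad|\psi(\Lambda\gamma s)-\psi(\Lambda\gamma)|^2<N\varepsilon_j\quad(\gamma\in\Gamma,\ s\in\Sigma).
\]
Choose a moderate $j$ with $4N(N\varepsilon_j)^{1/2}\le1/2$. Suppose that the orbit of the coset $\Lambda$ under $\langle\Sigma\rangle$ is infinite. Then at least $4N$ cosets can be reached from $\Lambda$ in at most $4N$ steps, and $|\psi|\ge1/2$ on all of them. This contradicts $\|\psi\|^2<N$. Hence $\Lambda\cap\langle\Sigma\rangle$ has finite index in $\langle\Sigma\rangle$, and therefore in $\Gamma$.
\end{proof}

Keeping $\Gamma$ fixed and letting $M$ vary, we obtain the following.

\begin{corollary}\label{cor}
For $\Gamma$ as in Theorem~\ref{main} there is a constant $C>0$ such that the following hold.
\begin{enumerate}
\item If $b\in\Gamma$ is not central, then the conjugates $\gamma b\gamma\inv$ with $\log\|\gamma\|\le C\|b\|^C$ generate a subgroup of finite index.
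\item Let $X$ be the symmetric space of $\G$ and let $\Lambda\le\Gamma$ be torsion-free of infinite index. For every $R\ge1$, the ball of radius $R$ around the base point of $\Lambda\bs X$ contains a point of injectivity radius at least $C\inv\log R-C$.
\end{enumerate}
\end{corollary}

\section{Generators of $\SL_1(\O)$ and $\U(\Z G)$}

A \emph{seed} is an element $u\in\SL_1(\O)$ none of whose positive powers is central. Fix a seed $u$ and an integer $1\le k\le M$. For $x\in\O$ invertible in $A$, put $N(x)=[\O:x\O]$, let $m(x)$ be the order of $u$ modulo $kN(x)\O$, and define
\[
u_x=x\inv u^{m(x)}x .
\]
Since $N(x)x\inv\in\O$, we have $u_x\in\SL_1(\O)$ and $u_x\equiv1\pmod{k\O}$.

\begin{definition}\label{system}
Let $\Y\subseteq\G$ be a finite set such that, for every $g\in\G$ with $\log\|g\|\le R$, there is $y\in\Y$ with $\|g\inv y\|\le M$. For each $y\in\Y$ choose any $x_y\in\O$, invertible in $A$, with $\|x_yy\|\le M$. Discard $y$ if there is no such element. We call the set of the $x_y$ a \emph{reduced system of radius $R$}.
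\end{definition}

One can take $|\Y|\le\exp(n^{O(1)}R)$. The lattices $\O y$ all have the covolume of $\O$. So, if $A$ is a division algebra and $M$ exceeds Minkowski's bound, no $y$ is discarded. If $M$ exceeds that bound by a factor $2^n$, then the first vector of an LLL-reduced basis \cite{LLL} of $\O y$ will do for $x_yy$.

\begin{theorem}\label{order}
There is an effectively computable absolute constant $c$ with the following property. Let $\O$, $n$ and $M$ be as in Theorem~\ref{main}, and let $u$ be a seed. Then the units $u_x$, with $x$ in any reduced system of radius $R\ge(2\|u\|)^{M^{n^c}}$, generate a subgroup of finite index in $\SL_1(\O)$.
\end{theorem}

\begin{proof}
Let $\gamma\in\Gamma$ with $\log\|\gamma\|\le R$, and choose $y\in\Y$ with $\|\gamma\inv y\|\le M$. This $y$ is not discarded, because $\gamma\inv$ is a possible choice for $x_y$. Let $x=x_y$ be the actual choice and put $z=x\gamma\in\O$. Then $z=(xy)(\gamma\inv y)\inv$ has moderate norm. Hence $N(x)=N(z)$, $\|z\inv\|$ and $m(x)\le(kN(x))^n$ are moderate too. Thus
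\[
\gamma\inv u_x\gamma=z\inv u^{m(x)}z
\]
has norm at most $M'=\lceil(2\|u\|)^{Q}\rceil$, for a moderate $Q\ge M$. It is not central, because $u$ is a seed. Apply Theorem~\ref{main} with $M'$ in place of $M$.
\end{proof}

Now let $G$ be a finite group. For $g\in G$ of order $|g|$, let $\hat g$ be the sum of the elements of $\langle g\rangle$. The \emph{bicyclic units} and the \emph{Bass units} are
\[
1+(1-g)h\hat g\qquad\text{and}\qquad(1+g+\dots+g^{i-1})^{\phi(|g|)}+\frac{1-i^{\phi(|g|)}}{|g|}\,\hat g,
\]
where $g,h\in G$, and $1\le i<|g|$ is prime to $|g|$.

Let $e$ be a primitive central idempotent of $\Q G$. We identify $\R Ge$ with a product of matrix algebras in such a way that the elements of $Ge$ are unitary. Let $\O_e$ be the order generated by $Ge$ and the integers of the centre of $\Q Ge$. It contains a $\Q$-basis of elements of norm $1$, and hence it has a $\Z$-basis of norm at most $|G|$. Computing coefficients by the regular trace shows that $|G|\O_e\subseteq\Z G$. So $1-e+\gamma\in\U(\Z G)$ whenever $\gamma\in\SL_1(\O_e)$ and $\gamma\equiv e\pmod{|G|\O_e}$. Denote the group of these units by $\Delta_e$.

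\begin{lemma}\label{seed}
If $\Q Ge$ has positive rank and degree $d$, then there is a Bass or bicyclic unit $w$ such that $u_e=(we)^d\,\Nrd(we)\inv$ is a seed in $\SL_1(\O_e)$.
\end{lemma}

\begin{proof}
It is enough to find $w$ such that no positive power of $we$ is central. Suppose that $(1-g)e$ and $\hat ge$ are both non-zero for some $g$. As $\Q Ge$ is simple, $(1-g)h\hat ge\ne0$ for some $h$, and the corresponding bicyclic unit will do.

Otherwise no non-trivial element of $Ge$ has the eigenvalue $1$. Then $\Q[ge]$ is a cyclotomic field for every $g$. By Lemma~\ref{bass}, the Bass units of $\Z\langle g\rangle$ generate, after projection, a subgroup of finite index in its group of integral units. Assume that each of them has a central power. A subgroup of finite index in these units generates a field containing the maximal real subfield, by Dirichlet's Unit Theorem. Hence $(g+g\inv)e$ is central for every $g$. These elements span the Hermitian matrices in $\R Ge$. So all $r_v=1$, a contradiction.
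\end{proof}

To sum up, we obtain the following theorem.

\begin{theorem}\label{groupring}
There is an effectively computable absolute constant $c$ with the following property. Let $G$ be a finite group and put $k=|G|$, $M=4^{|G|}$ and $R=\exp\exp(|G|^c)$. For each component $\Q Ge$ of rank at least two, take $u_e$ as in Lemma~\ref{seed} and any reduced system $X_e\subseteq\O_e$ of radius $R$. Then a subgroup of finite index in $\U(\Z G)$ is generated by
\begin{itemize}
\item the Bass units,
\item the units $1-e+x\inv u_e^{m(x)}x$, with $x\in X_e$ and $\Q Ge$ of rank at least two,
\item the groups $\Delta_e$, with $\Q Ge$ of rank one.
\end{itemize}
\end{theorem}

\begin{proof}
The formulas give $\log\|u_e\|\le|G|^{O(1)}$. By Theorem~\ref{order}, for each $e$ of rank at least two the units of the second kind generate a subgroup of finite index in $\Delta_e$. In rank zero $\SL_1(\O_e)$ is finite. The result follows from Lemma~\ref{bass}.
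\end{proof}

All infinite places of a component $\Q Ge$ have the same type. So a component of rank one has a single infinite place and dimension at most $16$, and only finitely many orders $\O_e$ of rank one occur for all finite groups together. Their norm one groups act on a single hyperbolic space, where Poincar\'e's classical method applies. Explicit generators for the $2\times2$ components are given in \cite{EKV}, and Schreier's lemma then yields generators of $\Delta_e$. No component of rank one occurs if $G$ has odd order or if $G=Q_8\times C_7$. For these groups the first two families suffice.

\appendix
\section{Appendix: Quoted Results}

We state here the known results used above, with the notation of Section 2.

\begin{lemma}\label{volume}
The volume of $\Gamma\bs\G$ is moderate.
\end{lemma}

Indeed, the discriminant of $\O$ is moderate. Hence so are the discriminants of $K$ and $A$, and the index of $\Gamma$ in the norm one group of a maximal order. The statement then follows from Prasad's volume formula \cite{Pra}.

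\begin{lemma}\label{gap}
Let $\G_v$ be a factor of $\G$, and let $f,f'\in L^2(\Gamma\bs\G)$ be smooth with integral zero. Then $\|f\|_2\preceq\|\nabla_vf\|_2$, where $\nabla_v$ denotes the derivatives along $\G_v$. Moreover, for every real diagonal $a\in\G_v$,
\[
|\langle\pi(a)f,f'\rangle|\preceq\|a\|^{-1/n^{O(1)}}\mathcal S(f)\,\mathcal S(f'),
\]
where $\mathcal S$ is an $L^2$-Sobolev norm of order $n^{O(1)}$.
\end{lemma}

This is the uniform spectral gap for the congruence lattice $\Gamma$. For $r_v\ge3$ it follows from \cite{Oh}, applied to $\SL_{r_v}(\R)$. For $\SL_2(\R)$ and $\SL_2(\C)$ it follows from the Jacquet--Langlands correspondence and the bound of Gelbart and Jacquet \cite{GJ}. For $\SL_2(\mathbf H)$ one applies the restriction principle of Burger and Sarnak \cite{BS} to the centralizer in $A$ of a quadratic extension of $K$ which is complex at $v$.

\begin{lemma}[\cite{BG}]\label{remez}
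Let $p$ be a real polynomial of degree at most $d$ on a cube $C\subseteq\R^N$, and let $\mathcal E\subseteq C$ have relative measure $\delta>0$. Then $\sup_C|p|\le(4N/\delta)^d\sup_{\mathcal E}|p|$.
\end{lemma}

\begin{lemma}[\cite{Vas,Ven}]\label{unip}
Let $A$ be a $2\times2$ matrix algebra over a division algebra, of rank at least two. A subgroup of $\Gamma$ which contains lattices in the unipotent radicals of two opposite parabolic $K$-subgroups has finite index.
\end{lemma}

\begin{lemma}[\cite{Bass}, see {\cite[Chapter 11]{JR}}]\label{bass}
A subgroup of $\U(\Z G)$ which contains the Bass units, and a subgroup of finite index in $\Delta_e$ for every $e$, has finite index. In particular, if $G$ is cyclic then the Bass units generate a subgroup of finite index.
\end{lemma}

\end{document}
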